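\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\N}{{\rm N}}
\newcommand{\hh}{\mathfrak h}
\newcommand{\sa}{\mathsf a}
\newcommand{\sm}{\mathsf m}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\def\GSp{{\rm GSp}}
\def\Sp{{\rm Sp}}
\def\GL{{\rm GL}}
\def\Aut{{\rm Aut}}
\def\spin{{\rm spin}}
\def\std{{\rm std}}
\def\tr{{\rm tr}}
\def\Pf{{\rm Pf}}
\def\ord{{\rm ord}}

\begin{document}

\title{Critical Values of Spinor $L$-functions in Genus Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

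\begin{abstract}
We prove the algebraicity and Galois equivariance predicted by Deligne's conjecture for the critical values of the spinor $L$-function of a Siegel cusp form of genus $3$, with the Petersson norm as period. The form may have any level, any central character and any vector-valued weight with $k_2+k_3-k_1\geq 5$, which is the whole range where this is the expected period. We treat the right half of the critical strip, including the center and $s=1$. As an application, we show that in level one the Petersson norms of such a form of general type and of its triality lift to genus $4$ agree up to an algebraic factor.
\end{abstract}

\maketitle

\section{\bf Introduction}

Critical values are all alike; every proof of their algebraicity is laborious in its own way.\footnote{with apologies to Tolstoy}
\vskip 5pt

The first half of this sentence is a conjecture of Deligne \cite{De}. In this paper we consider it for the spinor $L$-function $L(s,f,\spin)$, of degree $8$, of a holomorphic Siegel cuspidal eigenform $f$ of genus $3$. Let $k=(k_1\geq k_2\geq k_3\geq 4)$ be the weight of $f$, and set
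\[ |k|=k_1+k_2+k_3,\qquad (a,b,c)=(k_1-1,\,k_2-2,\,k_3-3). \]
With the center at $s=1/2$, the Archimedean factor is $\prod_{i=1}^4\Gamma_\C(s+w_i)$, where
\[ (w_1,w_2,w_3,w_4)=\tfrac12\,(a+b+c,\ a+b-c,\ a-b+c,\ |a-b-c|). \]
The {\em critical points} are the $m\in w_4+\Z$ with $1-w_4\leq m\leq w_4$. There are none if $a=b+c$. The other weights fall into two regions, and by analogy with triple products we call $k$ {\em balanced} if $a<b+c$, that is, if
\[ k_2+k_3-k_1\geq 5. \]
All scalar weights $\geq 5$ are balanced.

The distinction matters for the following reason. Deligne's period is governed by the sum of those weights of $\spin$ which are positive on $(a,b,c)$. In the balanced region this sum is $(1,1,1)$, as it is for the standard representation $\std$. One then expects the two $L$-functions to share a period, namely the Petersson norm $\langle f,f\rangle$; see Yoshida \cite{Yo} and the appendix of \cite{ERS}. In the other region the sum is $(2,0,0)$, and a different period is expected.

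\subsection{\bf The main result}
Let $\Q^{\rm cm}$ be the union of all CM fields, and let $\mathfrak g(\chi)$ be the Gauss sum of a Dirichlet character $\chi$. Our normalisations of $\langle f,f\rangle$ and of the action $f\mapsto\sigma f$ of $\Aut(\C)$ are recalled in \S\ref{S:siegel}.

\begin{thm}\label{T:main}
Let $f$ be a cuspidal eigenform of genus $3$, of balanced weight $k$, level $N$ and central character $\omega$, with Fourier coefficients in $\Q^{\rm cm}$. Let $m\geq 1/2$ be a critical point. Then for every large enough finite set $S$ of primes, $L^S(s,f,\spin)$ is holomorphic at $m$, the number
\[ \mathcal A(m,f)=\frac{L^S(m,f,\spin)}{\pi^{4m+|k|-6}\ \mathfrak g(\omega)^2\ \langle f,f\rangle} \]
is algebraic, and $\sigma(\mathcal A(m,f))=\mathcal A(m,\sigma f)$ for all $\sigma\in\Aut(\C)$.

One may take any $S$ containing the primes dividing $N$, provided that no Euler factor outside $S$ has a pole at $m$. This is automatic if $m>1$, if $f$ is tempered, or if $N=1$.
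\end{thm}

Twisting $f$ by a Dirichlet character $\chi$ preserves $\langle f,f\rangle$ and multiplies $\omega$ by $\chi^2$. So the theorem contains the same reciprocity law for all the values $L^S(m,f\otimes\chi,\spin)$, with an extra factor $\mathfrak g(\chi)^4$ in the denominator.
\vskip 5pt

The closest earlier result is that of Eischen, Rosso and Shah \cite{ERS}. They treat even scalar weights $\geq 12$, level $\Gamma^0(M)$, real characters $\chi$ and critical points $m\geq 4$. They also assume that $f$ has a nonzero Fourier coefficient at a maximal quaternion order, which is known in level one \cite{BD}. Vector-valued weights, the points $m=1,2,3$ and the factor $\mathfrak g(\chi)^4$ for non-real $\chi$ are listed there as open problems. To see the difference, consider the eight level one forms with cuspidal standard parameter and $a\leq 13$ (see \cite{CR} and \cite[\S 7]{CG}). Five of them have critical points, namely those with
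\[ (a,b,c)=(13,10,5),\ (13,10,7),\ (13,12,5),\ (13,12,7),\ (13,12,9). \]
All five are balanced and none is scalar-valued; for the first, the only critical points are $0$ and $1$. In another direction, when $f$ has a cuspidal lift to $\GL_8$, the work of Harder and Raghuram \cite{HR} controls ratios of consecutive critical values, but does not relate them to $\langle f,f\rangle$.

\subsection{\bf The method}
Like \cite{ERS}, we use Pollack's integral \cite{Po}, which pairs $f$ with an Eisenstein series on a quaternionic half-space of dimension $15$. It is a relative of Garrett's triple product integral \cite{Ga}. For the point $m$ we use the {\em holomorphic} Eisenstein series of weight $r=2m+4$. Three things have to be supplied.
\begin{itemize}
\item We pass from weight $r$ to weight $k$ by holomorphic differential operators, in the manner of \cite{JV,Ib}. Their space turns out to be isomorphic to the space in which $f$ takes its values (Proposition \ref{P:diff}). Hence the Archimedean integrals detect every nonzero Fourier coefficient.
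\item At the bad primes we choose data which isolate one arbitrary Fourier coefficient. This removes the conditions on maximal orders and on the level, and makes multiplicity one unnecessary.
\item For $m\leq 3$ the Eisenstein series diverges. The hardest case is $m=1$, $\omega=1$, where its singular Fourier coefficients need not vanish. The obstruction is related to the pole of the spinor $L$-function of lifts from ${\rm G}_2$ \cite{GS}. We remove it with the Hecke operator $\det(1-\spin)$ at a single prime. (For the analogous difficulty with the standard $L$-function, and a different remedy, see \cite{HK}.)
\end{itemize}

\subsection{\bf Triality and a period relation}
Using triality, Chenevier and Gan \cite{CG} lifted level one forms $f$ to $\GL_8$ and proved the functional equation of $\Lambda(s,f)=L(s,f,\spin)\prod_i\Gamma_\C(s+w_i)$. If $f$ is of {\em general type}, meaning that its standard parameter is cuspidal, and if $w_4\neq 0$, their lift descends to a Siegel cusp form $f^\sharp$ of genus $4$ with $L(s,f^\sharp,\std)=\zeta(s)L(s,f,\spin)$. In \S\ref{S:level1} we deduce:

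\begin{cor}\label{C:level1}
Let $f$ be as in Theorem \ref{T:main}, with $N=1$.
\begin{itemize}
\item[(i)] For every critical point $m$, the ratio $\Lambda(m,f)/\langle f,f\rangle$ lies in the field generated by the Fourier coefficients of $f$.
\item[(ii)] If $f$ is of general type and $f^\sharp$ is scaled to have algebraic Fourier coefficients, then $\langle f^\sharp,f^\sharp\rangle/\langle f,f\rangle$ is algebraic.
\end{itemize}
\end{cor}

Let us also say what is not proved here. As in \cite{ERS}, our period is automorphic: we construct no motive. For unbalanced weights we have only the weaker Proposition \ref{P:sharp}, and we treat the points $m<1/2$ only in level one. Finally, Lemma \ref{L:satake} and \S\ref{S:level1} use Arthur's classification \cite{A} and inherit its hypotheses. The first paragraph of Theorem \ref{T:main} is independent of \cite{A} when $k_3\geq 7$ and $(m,\omega)\neq(1,1)$.

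\section{\bf Siegel Modular Forms}\label{S:siegel}

\subsection{\bf Notation}
Let $G=\GSp_6$, with similitude $\nu$ and Siegel parabolic $P=MU$. We write
\[ n(X)=\begin{pmatrix}1&X\\0&1\end{pmatrix},\qquad \sm(\nu,D)=\begin{pmatrix}\nu\,{}^tD^{-1}&0\\0&D\end{pmatrix},\qquad \delta(u)=\sm(u,1), \]
and let $\Delta$ be the group of all $\delta(u)$. Let $\hh$ be the Siegel half-space of genus $3$, and $\psi$ the character of $\Q\backslash\A$ with $\psi_\infty(x)=e(x)=e^{2\pi ix}$. Let $(\rho,V)$ be the representation of $\GL_3$ of highest weight $k$. Fix a rational structure $V_\Q$ and a positive Hermitian form $(\ ,\ )$, linear in the first variable and rational on $V_\Q$, for which $\rho(D)$ has adjoint $\rho({}^t\bar D)$.

The space $M_k$ consists of the functions $F:\hh\times G(\A_f)\to V$ which are holomorphic in $Z=X+iY$, right invariant under an open subgroup, and satisfy
\[ F(\gamma Z,\gamma g)=\rho(CZ+D)F(Z,g)\qquad\text{for }\gamma=\left(\begin{smallmatrix}*&*\\C&D\end{smallmatrix}\right)\in G(\Q)^+. \]
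We write $F(Z,g)=\sum_T\sa(T,g;F)\,e(\tr\,TZ)$, so that $\sa(T,n(X)g;F)=\psi(\tr\,TX)\,\sa(T,g;F)$. By strong approximation, $F$ is determined by its values at $g=\delta(u)$, $u\in\hat\Z^\times$. If $f$ is a cusp form, set
\[ \langle f,F\rangle=\int_{G(\Q)^+\backslash\hh\times G(\A_f)}(\rho(Y)f,F)\ |\nu(g)|^{|k|}\ \frac{dX\,dY}{(\det Y)^4}\,dg, \]
where $G(\hat\Z)$ has volume $1$. In level one this is the classical product, up to a rational factor.

The action $(h\cdot F)(Z,g)=|\nu(h)|^{|k|/2}F(Z,gh)$ is unitary on cusp forms. An {\em eigenform of level $N$} is a nonzero cusp form $f$, fixed by the principal congruence subgroup $K$ of level $N$, which is an eigenvector of the spherical Hecke algebras at all $p\nmid N$. For the unitary action it has Satake parameters ${\rm c}_p(f)\in{\rm GSpin}_7(\C)$, and a central character $\omega$ of finite order and of parity $(-1)^{|k|}$. We normalise $\spin$ so that its trace corresponds to $p^{-3}$ times the double coset of $\delta(p)$.

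We view Dirichlet characters as Hecke characters, and write $\chi(p)$ for the value on a uniformizer at $p$. For $\sigma\in\Aut(\C)$, define $u_\sigma\in\hat\Z^\times$ by $\sigma(\psi(x))=\psi(u_\sigma x)$ on $\A_f$. Recall that if $n\geq 1$ and $\chi$ has parity $(-1)^n$, then $L^S(n,\chi)\neq0$ and
\begin{equation}\label{E:dirichlet}
\sigma\Big(\frac{L^S(n,\chi)}{(2\pi i)^n\mathfrak g(\chi)}\Big)=\frac{L^S(n,\sigma\chi)}{(2\pi i)^n\mathfrak g(\sigma\chi)},\qquad \sigma(\mathfrak g(\chi))=\sigma\chi(u_\sigma)\,\mathfrak g(\sigma\chi).
\end{equation}
By the theory of canonical models (\cite[\S 10]{S2}, \cite{Ha}), the formula
\begin{equation}\label{E:galois}
\sa(T,\delta(u_\sigma)g;\sigma F)=\sigma(\sa(T,g;F))
\end{equation}
defines a semilinear action of $\Aut(\C)$ on $M_k$. It preserves cusp forms, commutes with right translations, and its fixed vectors span $M_k$.

\subsection{\bf Hecke eigenvalues}
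From now on, and until \S\ref{S:level1}, $k$ is balanced and $f$ is an eigenform of level $N$. Note that $k_3\geq5$, so $c\geq 2$.

\begin{lemma}\label{L:satake}
(i) For $p\nmid N$, the eigenvalues of $\std({\rm c}_p(f))$ and of $\spin({\rm c}_p(f))$ have absolute value at most $p$.

(ii) If $\omega=1$, then $\det(1-\spin({\rm c}_p(f)))\neq0$ for infinitely many $p$.
\end{lemma}

\begin{proof}
(i) By \cite{A}, the standard parameter of $f$ is a sum $\boxplus_i\,\tau_i\boxtimes S_{d_i}$ of dimension $7$, with infinitesimal character $(0,\pm a,\pm b,\pm c)$. Here $\tau_i$ is self-dual and cuspidal on $\GL_{n_i}$, orthogonal if $d_i$ is odd and symplectic if $d_i$ is even. Each $\tau_i$ is regular algebraic up to twist, hence tempered at its unramified places \cite{Cl}. A summand with $n_i=1$ and $d_i>1$ would force $c=1$. So at most one summand has $d_i>1$, and it has $n_i=2$ and $d_i\leq3$. If $1,x_1^{\pm1},x_2^{\pm1},x_3^{\pm1}$ are the eigenvalues of $\std({\rm c}_p(f))$, we may thus assume that $|x_1|=|x_2|\in\{1,p^{1/2},p\}$ and $|x_3|=1$. The squares of the eigenvalues of $\spin({\rm c}_p(f))$ are the $\omega(p)x_1^{\pm1}x_2^{\pm1}x_3^{\pm1}$, and (i) follows.

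(ii) The Galois representations of the $\tau_i$ \cite{CH} give a $7$-dimensional representation with Frobenius classes $\std({\rm c}_p(f))$ and Hodge--Tate weights $0,\pm a,\pm b,\pm c$. Suppose that $\prod(1-x_1^{\pm1}x_2^{\pm1}x_3^{\pm1})$ vanishes for almost all $p$. By Chebotarev's theorem it vanishes on the Zariski closure of the image, hence on the Hodge--Tate cocharacter. This is impossible, since $a\pm b\pm c\neq0$.
\end{proof}

Let $\cV$ be the space of cusp forms fixed by $K$ with the same Hecke eigenvalues as $f$ at almost all primes. They all have central character $\omega$. Define ${\rm pr}_\cV:M_k\to\cV$ by $\langle f',F\rangle=\langle f',{\rm pr}_\cV F\rangle$ for all $f'\in\cV$.

\begin{lemma}\label{L:proj}
We have $\sigma\circ{\rm pr}_\cV={\rm pr}_{\sigma\cV}\circ\sigma$. If $\sigma$ fixes $\Q^{\rm cm}$, then $\sigma\cV=\cV$.
\end{lemma}

\begin{proof}
Averaging over $K$ commutes with $\sigma$, so we may work in $M_k^K$. Consider the Hecke algebra over $\Q$ outside a large set of primes, acting by right translations. It is stable under adjunction, so its eigenvalues on cusp forms lie in $\Q^{\rm cm}$. This gives the second assertion. It also shows that $\cV$ is orthogonal to the generalised eigenspaces of $M_k^K$ other than that of $f$. It remains to see that the generalised eigenspace of $f$ is cuspidal, for then it equals $\cV$ and ${\rm pr}_\cV$ is a Hecke projector.

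An eigensystem in the quotient of $M_k^K$ by the cusp forms occurs in the constant term along the Klingen parabolic. There the $\GL_1$ of the Levi factor acts by characters of absolute value $|\cdot|^{k_3}$, since the Siegel operator takes values in the subspace of $V$ where ${\rm diag}(1,1,y)$ acts by $y^{k_3}$ \cite{We}. So its standard Satake parameters have an eigenvalue of absolute value $p^{k_3-3}\geq p^2$. For $f$ this is excluded by Lemma \ref{L:satake}(i). If $k_3\geq7$, it is already excluded by the bound $p^3$, valid for any unitary representation.
\end{proof}

\section{\bf The Quaternionic Half-Space}

\subsection{\bf Pollack's embedding}
We recall the construction of \cite{Po}. Fix a positive definite $T\in{\rm Sym}_3(\Q)$. Let $e_1,e_2,e_3$ generate its Clifford algebra, with $e_ie_j+e_je_i=2T_{ij}$. The even part is a definite quaternion algebra $B$; let $B^0$ be its trace zero part. Let $J$ be the space of Hermitian $3\times3$ matrices over $B$, with cubic norm $\N$, adjoint $H\mapsto H^\#$ and trace pairing $(\ ,\ )$. We have
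\[ J={\rm Sym}_3\oplus J^-,\qquad J^-=\wedge^2\Q^3\otimes B^0. \]
The matrix $A=(e_ie_j)\in J$ is positive semidefinite of rank one. Its symmetric part is $T$, and its component in $J^-$ is a tensor of rank $3$.

The group $G(\R)^+$ acts by fractional linear transformations on $\mathfrak H=\{X+iY\in J_\C:Y>0\}$, which contains $\hh$. There is a factor of automorphy $j(g,Z)$, polynomial in $Z$, which extends $\det(CZ+D)$. Let $\mathbb W$ be the $32$-dimensional space of polynomials
\[ v(Z)=v_3\N(Z)+(v_2,Z^\#)+(v_1,Z)+v_0 \]
on $J$, where $v_0,v_3$ are scalars and $v_1,v_2\in J$. Then $G$ acts on $\mathbb W$ by
\[ (vg)(Z)=\nu(g)^{-1}j(g,Z)\,v(gZ), \]
a scalar matrix acting by the same scalar. Put $\N_X(Z)=\N(Z+X)$. The nonzero multiples of the $\N_X$ form the {\em big cell} $\cC^\circ$. Its Zariski closure $\cC$ in $\mathbb W-\{0\}$ is the cone of rank one elements. It is smooth and irreducible of dimension $16$, and is the highest weight orbit of a group ${\bf G}\supset G$ of type $D_6$.

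The linear form $\ell(Z)=(A,Z)$ lies in $\cC$, and
\begin{equation}\label{E:action}
(\ell\,n(X)\,\sm(\nu,D))(Z)=(\det(D)\,D^{-1}A\,{}^tD^{-1},Z)+\nu^{-1}\det(D)\,\tr(TX).
\end{equation}
On $J^-\simeq\Q^3\otimes B^0$, the map $H\mapsto\det(D)D^{-1}H\,{}^tD^{-1}$ is ${}^tD\otimes1$. Let $U_0=\{n(X):\tr\,TX=0\}$.

\begin{lemma}[Pollack]\label{L:orbit}
The stabilizer of $\ell$ in $G$ is $U_0\Delta$. The orbit $\Omega$ of $\ell$ is open in $\cC$, and $\Omega(F)=\ell\,G(F)$ for every field $F\supset\Q$.
\end{lemma}

\begin{proof}
The action of $\Aut(B)$ on $\mathbb W$ commutes with $G$. Its $B^0$-isotypic part consists of the $v$ with $v_1,v_2\in J^-$ and $v_0=v_3=0$, and is the tensor product of $B^0$ with a $6$-dimensional $G$-module. In this module, the subspace $v_2=0$ has stabilizer $P$, and is spanned by the component of $\ell$. So the stabilizer of $\ell$ lies in $P$, and \eqref{E:action} determines it. The rest follows from $\dim G-\dim U_0\Delta=16$ and $H^1(F,U_0\Delta)=1$.
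\end{proof}

\subsection{\bf Differential operators}
Fix a critical point $m\geq1/2$, and put
\[ r=2m+4,\qquad d=(|k|-3r)/2. \]
Thus $5\leq r\leq k_2+k_3-k_1$ and $r\equiv|k|\bmod 2$. For a polynomial map $R:J\to V$, let $\cD_R$ be the constant coefficient operator in $\partial/\partial Z$ sending $e((H,Z))$ to $R(H)e((H,Z))$, followed by restriction to $\hh$. Let $\mathcal R$ be the space of those $R$ which are defined over $\Q$, homogeneous of degree $d$, and satisfy
\begin{equation}\label{E:cov}
\cD_R(F|_rg)=(\cD_RF)|_\rho g\qquad(g\in\Sp_6(\R))
\end{equation}
for holomorphic $F$ on $\mathfrak H$. As $g$ acts holomorphically, \eqref{E:cov} then holds for all smooth $F$.

\begin{prop}\label{P:diff}
The map $R\mapsto R(A)$ is an isomorphism $\mathcal R\to V_\Q$.
\end{prop}

\begin{proof}
We first show that $\dim\mathcal R\geq\dim V$. Consider the jets of order $d$ along $\hh$ of holomorphic functions of weight $r$, filtered by order of vanishing. The $i$-th graded piece is the space of holomorphic functions on $\hh$ of weight
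\[ {\det}^r\otimes{\rm Sym}^i(\wedge^2\C^3\otimes\C^3)=\bigoplus_{|\mu|=i}\big({\det}^r\otimes S_\mu(\wedge^2\C^3)\big)\otimes S_\mu(\C^3), \]
the last factor being a multiplicity space. The summand of index $\mu$ has highest weight
\[ k'=(r+\mu_1+\mu_2,\ r+\mu_1+\mu_3,\ r+\mu_2+\mu_3). \]
Our conditions on $r$ say that $k'=k$ for exactly one partition $\mu$, and this has $|\mu|=d$. So $V$ occurs in the last piece only, with multiplicity $\dim S_\mu(\C^3)=\dim V$.

The center of $U(\mathfrak{sp}_6)$ acts on functions of weight $k'$ by the infinitesimal character $(k_1'-1,k_2'-2,k_3'-3)$. These characters are distinct, since $k'_3\geq5$. Choose a central element $\zeta$, defined over $\Q$, which acts by $1$ in weight $k$ and by $0$ in the other weights which occur. Then $\zeta^{d+1}$ projects the jets equivariantly onto the weight $k$ part of the last piece. Its components are $\dim V$ independent differential operators satisfying \eqref{E:cov}. They are defined over $\Q$, because $\mathfrak{sp}_6(\Q)$ acts by operators with rational polynomial coefficients. Equivariance under translations and dilations shows that they have constant coefficients and are homogeneous of degree $d$.

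Now suppose that $R(A)=0$. Since $\ell$ is linear,
\begin{equation}\label{E:linear}
\cD_R(\ell^{-r})=(-2\pi i)^{-d}\,r(r+1)\cdots(r+d-1)\,R(A)\,(\tr\,TZ)^{-r-d},
\end{equation}
so $\cD_R$ kills $\ell^{-r}$. By \eqref{E:cov} and homogeneity it kills $v^{-r}$ for all $v\in\ell\,G(\R)^+$. This set is Zariski dense in $\cC$, so $\cD_R$ kills $\N_X^{-r}$ for all $X\in J_\R$. Thus $R(\partial/\partial Z)\N^{-r}=0$ on $\mathfrak H$. But for $r>4$, the function $\N(Z)^{-r}$ is a nonzero multiple of the convergent integral $\int_{H>0}e((H,Z))\N(H)^{r-5}dH$ \cite[\S 1]{S1}. Hence $R$ vanishes on the positive cone, and $R=0$.
\end{proof}

\section{\bf Eisenstein Series}\label{S:eis}

\subsection{\bf The data}\label{SS:data}
Let $S$ be a finite set of primes containing those dividing $2N$, such that $T\in\GL_3(\Z_p)$ for $p\notin S$. For such $p$ the entries of $A$ generate a maximal order of $B_p\simeq M_2(\Q_p)$. This defines a lattice $J(\Z_p)$, and $(J(\Z_p),\N)\simeq(\wedge^2\Z_p^6,\Pf)$. Let $\|v\|$ be the maximum of the absolute values of the coefficients of a polynomial $v$ on this lattice. Let $\alpha_p^\circ$ be the characteristic function of $\|v\|\leq1$ on $\cC(\Q_p)$; it is $G(\Z_p)$-invariant.

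We consider functions $\alpha=\alpha_S\otimes\bigotimes_{p\notin S}\alpha_p$, where
\[ \alpha_S\in C_c^\infty(\Omega(\Q_S)),\qquad\alpha_S(uv)=\omega(u)\alpha_S(v)\quad(u\in\Z_S^\times), \]
and $\alpha_p=\alpha_p^\circ$, with two adjustments in low weight.
\begin{itemize}
\item[(a)] If $r=5$, we require that $S$ contain a prime $p\nmid N$ with $\omega(p)=1$.
\item[(b)] If $r=6$ and $\omega=1$, we fix a prime $p_0\notin S$. Write the Hecke operator of ${\rm PGSp}_6(\Q_{p_0})$ with Satake transform $\det(1-\spin)$ as $\phi\mapsto\sum_iq_i\,\phi(\,\cdot\,g_i)$, with $q_i\in\Q$ and $g_i\in P(\Q_{p_0})$. We then take
\[ \alpha_{p_0}(v)=\sum_iq_i\,|\nu(g_i)|^3\,\alpha_{p_0}^\circ(vg_i). \]
\end{itemize}
For $Z\in\mathfrak H$, $g\in G(\A_f)$ and ${\rm Re}(t)$ large, set
\[ E(Z,g;t)=|\nu(g)|^{t-r-d}\sum_{v\in\cC(\Q)}\alpha(vg)\,v(Z)^{-r}\,|v(Z)|^{-2t}\,\N(Y)^t. \]
This is a Siegel Eisenstein series of ${\bf G}$. By Langlands \cite{La} it continues meromorphically in $t$, as a smooth function of uniform moderate growth. For $\gamma\in G(\Q)^+$ we have $E(\gamma Z,\gamma g;t)=\nu(\gamma)^dj(\gamma,Z)^rE(Z,g;t)$. So for $R\in\mathcal R$, the function $\cD_RE$ transforms like an element of $M_k$.

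\begin{thm}\label{T:eis}
The series $E$ is regular at $t=0$, and its value there is holomorphic in $Z$. The forms
\[ F_{\alpha,R}=(2\pi i)^{-r}\,\cD_RE(\,\cdot\,,\,\cdot\,;0)\in M_k \]
satisfy $\sigma F_{\alpha,R}=F_{\sigma\alpha,R}$ for all $\sigma\in\Aut(\C)$.
\end{thm}

The proof needs two local lemmas.

\subsection{\bf Siegel series}
Let $L$ be a $\Z_p$-lattice of rank $2n$. For $X\in\wedge^2L\otimes\Q_p$, define $\mu(X)$ by $p^{\mu(X)}=\|\Pf(\,\cdot+X)\|$. For an alternating form $H$ on $L\otimes\Q_p$ and small $x$, put
\[ b_n(H,x)=\int x^{\mu(X)}\psi(-H(X))\,dX,\qquad{\rm vol}(\wedge^2L)=1. \]
It vanishes unless $H$ is integral on $L$. The next lemma is classical (see \cite{HS}); we recall the argument because we need it for singular $H$.

\begin{lemma}\label{L:siegel}
Let $H$ be an integral alternating form of rank $2j$ on $\Z_p^6$, and $\bar H$ the induced form on the quotient by its radical. There is a polynomial $F_j(\bar H,x)\in\Z[x]$, equal to $1$ if $\bar H$ is unimodular, such that
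\begin{align*}
b_j(\bar H,x)&=F_j(\bar H,x)\prod_{i=0}^{j-1}(1-p^{2i}x),\\
b_3(H,x)&=F_j(\bar H,p^{12-4j}x)\ \frac{(1-x)(1-p^2x)(1-p^4x)}{\prod_{i=0}^{2-j}(1-p^{5+2i}x)}.
\end{align*}
\end{lemma}

\begin{proof}
Take $x=p^{-2l}$ with $l$ large, and let $\beta$ be the standard symplectic form on $\Z_p^{2l}$. Putting $X$ in normal form, one sees that $x^{\mu(X)}$ is the average of $\psi((\phi^*\beta)(X))$ over $\phi\in{\rm Hom}(L,\Z_p^{2l})$. So $b_n(H,x)$ is the density at $H$ of the distribution of $\phi^*\beta$. Sort the $\phi$ by the lattice $L'=\phi^{-1}(\Z_p^{2l})\supset L$, and count injective isometries of $L'/pL'$ into $\mathbb F_p^{2l}$. This gives
\[ b_n(H,x)=\sum_{L'}(p^{2n-1}x)^{{\rm length}(L'/L)}\prod_{i=0}^{2n-1-h(L')}(1-p^{2i}x). \]
The sum is over the $L'\supset L$ on which $H$ is integral, and $2h(L')$ is the rank of $H$ on $L'/pL'$. For $\bar H$ the sum is finite and $h(L')\leq j$, whence the first formula.

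For $H$, sort the $L'$ by their intersection with the radical and their image $\bar L'$ in the quotient. Each pair arises from $[\bar L':\bar L]^{6-2j}$ lattices $L'$. Summing over the lattices in the radical, we get
\[ b_3(H,x)=b_j(\bar H,p^{12-4j}x)\prod_{i=0}^{5-2j}\frac{1-p^{2i}x}{1-p^{5+i}x}, \]
which simplifies to the second formula.
\end{proof}

We shall also use the functional equation of the Siegel series \cite{Ka,HS}, for $j\leq2$ only: as a polynomial in $y=p^{2j-1}x$,
\begin{equation}\label{E:palin}
F_j(\bar H,x)\ \text{ is palindromic of degree }\ n=\ord\,\Pf(\bar H).
\end{equation}
Explicitly, $F_1=\sum_{i=0}^ny^i$ and $F_2=\sum_{l=0}^{n_1}p^{2l}\sum_{i=l}^{n-l}y^i$, where $p^{n_1}$ is the content of $\bar H$.

\subsection{\bf The auxiliary prime}
Let $p=p_0$. For $v\in\cC(\Q_p)$ and $g\in G(\Q_p)$, put $\Phi_z(v,g)=|\nu(g)|^z\|vg\|^{-2z}$. We prove in Corollary \ref{C:kill} of Appendix A that
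\begin{equation}\label{E:kill}
\sum_iq_i\,\Phi_2(v,g_i)=0\qquad\text{for all }v\in\cC(\Q_p).
\end{equation}
This is an identity in weight $2z=4$, and we need to transport it to weight $6$. For $H\in J(\Q_p)$, let $I_H(z,g)$ be the meromorphic continuation of $\int_{J(\Q_p)}\Phi_z(\N_X,g)\psi(-(H,X))\,dX$.

\begin{lemma}\label{L:aux}
If $\N(H)=0$, then $\sum_iq_i\,I_H(3,g_i)=0$.
\end{lemma}

\begin{proof}
An element $g\in P(\Q_p)$ acts on $J$ by an affine map $Z\mapsto\theta Z+X_0$, where $\theta$ multiplies $\N$ by a scalar $\N(\theta)$. One has $\Phi_z(v,g)=|\N(\theta)|^z\|v\circ g\|^{-2z}$. A change of variables gives
\[ I_H(z,g)=\psi((H,X_0))\,|\N(\theta)|^{5-z}\,b_3(H\circ\theta,p^{-2z}), \]
which is regular at $z=3$ by Lemma \ref{L:siegel}.

View $H$ as an alternating form of rank $2j\leq4$ on $\Q_p^6$. Let $Z\mapsto\bar Z$ be the projection of $J$ to $\bar J=\wedge^2(\Q_p^6/{\rm Rad}\,H)$. For $X\in\bar J$, the polynomial $v_X(Z)=\Pf(\bar Z+X)$ is a limit of elements of $\cC^\circ$, so lies in $\cC$. As $\theta$ is a scalar times an exterior square, there is an automorphism $\bar\theta$ of $\bar J$ of the same kind which carries the image of $J(\Z_p)$ to that of $\theta J(\Z_p)$. Say it multiplies $\Pf$ by $\Pf(\bar\theta)$. The nondegenerate part of $H\circ\theta$ is isomorphic to $\bar H\circ\bar\theta$, and
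\begin{align*}
I'_H(z,g)&:=\int_{\bar J}\Phi_z(v_X,g)\,\psi(-\bar H(X))\,dX\\
&\phantom{:}=\psi((H,X_0))\,|\N(\theta)|^z\,|\Pf(\bar\theta)|^{2j-1-2z}\,b_j(\bar H\circ\bar\theta,p^{-2z}).
\end{align*}
Now $I_H(3,g)$ involves $F_j$ at $y=p^{5-2j}$, while $I'_H(2,g)$ involves it at $y=p^{2j-5}$, multiplied by $\prod_{i<j}(1-p^{2i-4})\neq0$. By \eqref{E:palin},
\[ I_H(3,g)=c_H\,I'_H(2,g) \]
with $c_H$ independent of $g$.

Finally, for given $g$, the integral $I'_H(z,g)$ may be taken over any large enough ball, independently of $z$. Indeed, after a translation, $\Phi_z(v_X,g)$ is invariant in $X$ under a compact open subgroup of $\GL_{2j}(\Q_p)$. The average of $\psi(-\bar H(X))$ over this subgroup has compact support, since the orbit of $\bar H$ is open. We may therefore apply \eqref{E:kill} under the integral sign, and the lemma follows.
\end{proof}

\subsection{\bf The Fourier expansion}
For $H\in J_\R$ of rank $j$, with $j_+$ positive eigenvalues, set
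\[ \xi(Y,H;t)=\int_{J_\R}\N(X+iY)^{-r}\,|\N(X+iY)|^{-2t}\,e(-(H,X))\,dX. \]
Let $\Gamma_n(s)=\pi^{n(n-1)}\prod_{i=0}^{n-1}\Gamma(s-2i)$. We use two results of Shimura \cite[Thm. 4.2, (4.34), (4.35)]{S1}.
\begin{itemize}
\item[(S1)] $\xi(Y,H;t)$ is the product of $\Gamma_{3-j}(r+2t-5)/\Gamma_{3-j_+}(t)$ and an entire function of $t$.
\item[(S2)] If $H>0$, then $\xi(Y,H;0)=\kappa\,(2\pi i)^{3r-6}\,\N(H)^{r-5}\,e^{-2\pi(H,Y)}$.
\end{itemize}
Here and below, $\kappa$ denotes a nonzero rational constant, not always the same, depending only on $T,k,r,N$ and $S$. Note that rational lattices in $J_\R$ have rational covolume, since the norm form of $B$ has square discriminant.

\begin{proof}[Proof of Theorem \ref{T:eis}]
The $G(\Q_S)$-translates of $\cC^\circ(\Q_S)$ cover $\Omega(\Q_S)$ and are stable under scalars. Since $\Aut(\C)$ commutes with right translations, we may cut $\alpha_S$ into pieces and assume that it is supported in $\cC^\circ(\Q_S)$. It is enough to consider $g=\delta(u)$ with $u\in\hat\Z^\times$. Then only the big cell contributes to $E$. Let $\hat\varphi(H,t)$ be the integral against $\psi(-(H,X))$ of the Schwartz function
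\[ \varphi(X,t)=\int_{\Q_S^\times}\alpha_S(y\N_X)\,\omega^{-1}(y)\,|y|^{r+2t}\,d^\times y \]
on $J(\Q_S)$; it is entire in $t$. At $p\notin S$, the analogous integral of $\alpha_p^\circ$ is $x_p^{\mu(X)}/(1-x_p)$, with $x_p=\omega^{-1}(p)p^{-r-2t}$. Also $\N_X\delta(u)=u^2\N_{X/u}$. By Poisson summation and Lemma \ref{L:siegel}, the coefficient of $e((H,X))$ in $E(Z,\delta(u);t)$, for $H$ of rank $j$, is
\begin{multline}\label{E:coeff}
\kappa\,\N(Y)^t\,\xi(Y,H;t)\ \omega(u)^2\,\hat\varphi(uH,t)\prod_{p\notin S}F_j(\bar H,p^{12-4j}x_p)\\
\times\ \frac{\prod_{i=0}^{2-j}L^S(r+2t-5-2i,\omega^{-1})}{L^S(r+2t-2,\omega^{-1})\,L^S(r+2t-4,\omega^{-1})}.
\end{multline}
We set $F_j=0$ if $H$ is not integral at $p$. In case (b), the factor $F_j$ at $p_0$ is replaced by $\sum_iq_i|\nu(g_i)|^{-t}I_H(3+t,g_i)$, times a function regular at $t=0$.

The denominator in \eqref{E:coeff} is finite and nonzero at $t=0$, since $\omega$ is odd when $r=5$. If $j=3$, then by (S1) the coefficient is regular at $t=0$, and vanishes there unless $H>0$. Suppose that $j<3$. The factor $\Gamma_{3-j_+}(t)^{-1}$ vanishes to order at least $3-j$. The possible poles come from the $3-j$ functions
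\[ \Gamma(r+2t-5-2i)\,L^S(r+2t-5-2i,\omega^{-1}),\qquad0\leq i\leq2-j, \]
each of which has at most a simple pole at $t=0$. The one with $i=0$ is regular if $r\geq7$, or if $r=6$ and $\omega\neq1$. It is also regular if $r=5$, as $L^S(0,\omega^{-1})=0$ by (a). If $r=6$ and $\omega=1$, its pole is cancelled by the zero of Lemma \ref{L:aux}. So in all cases the coefficient vanishes at $t=0$.

It follows that $E$ is regular at $t=0$, and by (S2) that
\[ (2\pi i)^{-r}E(Z,\delta(u);0)=\sum_{H>0}\mathsf b(H,u;\alpha)\,e((H,Z)), \]
where
\[ \mathsf b(H,u;\alpha)=\frac{\kappa\,(2\pi i)^{2r-6}\,\omega(u)^2}{L^S(r-2,\omega^{-1})L^S(r-4,\omega^{-1})}\ \N(H)^{r-5}\,\hat\varphi(uH,0)\prod_{p\notin S}F_3(H,\omega^{-1}(p)p^{-r}). \]
In case (b), the modified factor at $p_0$ is rational, because $\alpha_{p_0}$ has rational values and is invariant under $\delta(\Z_{p_0}^\times)$. Now $\sigma(\hat\varphi(uH,0))=\widehat{\sigma\varphi}(u_\sigma uH,0)$. Together with \eqref{E:dirichlet} this gives
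\[ \sigma(\mathsf b(H,u;\alpha))=\mathsf b(H,u_\sigma u;\sigma\alpha). \]
The coefficient $\sa(T',\delta(u);F_{\alpha,R})$ is the finite sum of the $R(H)\mathsf b(H,u;\alpha)$ over the $H>0$ with symmetric part $T'$. We conclude by \eqref{E:galois}.
\end{proof}

\section{\bf The Critical Values}

\subsection{\bf Isolating a Fourier coefficient}
Let $T>0$ and $u\in\hat\Z^\times$ be such that $\sa(T,\delta(u);\,\cdot\,)$ is not identically zero on $\cV$. Let $S$ be as in \S\ref{SS:data}, and so large that the elements of $\cV$ have the same Hecke eigenvalues outside $S$. Define $\Psi$ on $G(\Q_S)$ by
\[ \Psi(n(X)\,z\,\delta(u)\,h)=\psi(\tr\,TX)\,\omega(z)\qquad(z\in\Z_S^\times,\ h\in K_S), \]
and by $0$ on elements not of this form. This is consistent, since a nonzero Fourier coefficient transforms in the same way. Put
\[ \alpha_S(\ell g)=\int_{\Q_S^\times}\Psi(\delta(y)g)\,\frac{dy}{|y|}, \]
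which is well defined by Lemma \ref{L:orbit}. As a function of $\tr\,TX$, the value $\alpha_S(\ell\,n(X)g)$ is the Fourier transform of an element of $C_c^\infty(\Q_S^\times)$. Hence $\alpha_S$ has compact support, and Fourier inversion gives
\begin{equation}\label{E:invert}
\int_{U_0(\Q_S)\backslash U(\Q_S)}\alpha_S(\ell\,n(X)g)\,\psi(-\tr\,TX)\,dX=\Psi(g).
\end{equation}
Call the resulting datum $\alpha(T,u,\omega)$. From $\delta(u_\sigma)n(X)=n(u_\sigma X)\delta(u_\sigma)$ we get
\begin{equation}\label{E:sigmaalpha}
\sigma\alpha(T,u,\omega)=\alpha(T,u_\sigma u,\sigma\omega).
\end{equation}

In case (b), we choose $p_0$ by Lemma \ref{L:satake}(ii) so that $q(f):=\det(1-\spin({\rm c}_{p_0}(f)))$ is nonzero. Otherwise we put $q(f)=1$. In both cases $\sigma(q(f))=q(\sigma f)$. Set
\[ \cL(f)=\pi^{8-|k|}\,q(f)\,\frac{L^S(m,f,\spin)}{L^S(2m,\omega)\,L^S(2m+2,\omega)}. \]

\begin{prop}\label{P:integral}
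The function $L^S(s,f,\spin)$ is holomorphic at $m$. There is an element $\Theta\in\GL(V_\Q)$, depending only on $T,k,r,N$ and $S$, such that for $\alpha=\alpha(T,u,\omega)$, $R\in\mathcal R$ and $f'\in\cV$,
\[ \langle f',F_{\alpha,R}\rangle=\cL(f)\cdot\big(\sa(T,\delta(u);f'),\ \Theta R(A)\big). \]
\end{prop}

\begin{proof}
Take $t$ real and large. By the condition on the support of $\alpha_S$, only $\Omega(\Q)=\ell\,G(\Q)^+$ contributes to $E$. Unfold this sum and integrate over $U_0(\Q)\backslash U_0(\A)$. This leaves the Fourier terms of $f'$ of index $yT$ with $y\in\Q_{>0}$, which $\Delta(\Q)^+$ permutes simply transitively. With $W(g)=|\nu(g)|^{|k|/2}\sa(T,g;f')$ we obtain
\begin{equation}\label{E:unfold}
\langle f',\cD_RE(\,\cdot\,,\,\cdot\,;t)\rangle=\kappa\,\Big(\int_{U_0(\A_f)\backslash G(\A_f)}\bar\alpha(\ell g)\,|\nu(g)|^{m+2+t}\,W(g)\,dg,\ \ \eta(t)\Big),
\end{equation}
where
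\[ \eta(t)=\int_{U_0(\R)\backslash\hh}\rho(Y)h_t(Z)\,\overline{e(\tr\,TZ)}\,\frac{dX\,dY}{(\det Y)^4},\qquad h_t=\cD_R\big(\ell^{-r}|\ell|^{-2t}\N(Y)^t\big). \]

\vskip 5pt
\noindent{\em The finite places.} The function $W$ is bounded, and for $p\notin S$ it vanishes on $\sm(\nu,D)$ unless $\nu D^{-1}T\,{}^tD^{-1}$ is integral. With \eqref{E:action}, this gives absolute convergence for large $t$. We integrate over the primes outside $S$ one at a time, using Proposition \ref{P:unram}. In case (b), a change of variables moves the Hecke operator at $p_0$ onto $W$. This produces an entire factor $q(f,t)$ with $q(f,0)=q(f)$; in the other cases put $q(f,t)=1$. At $S$, formula \eqref{E:invert} leaves the integral of $\bar\Psi W$ over $U(\Q_S)\backslash G(\Q_S)$, which is $\kappa W(\delta(u))$. So the integral in \eqref{E:unfold} equals
\[ \kappa\,q(f,t)\,\frac{L^S(m+t,f,\spin)}{L^S(2m+2t,\omega)\,L^S(2m+2t+2,\omega)}\ \sa(T,\delta(u);f'). \]

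\vskip 5pt
\noindent{\em The Archimedean place.} Let $\tau={\rm Re}(t)$ and $v=\ell\,n(X)\sm(1,Y^{-1/2})$. By \eqref{E:cov}, $\rho(Y^{1/2})h_t(Z)$ is the value at $i1_3$ of the function obtained from $h_t$ on replacing $\ell$ by $v$. Now $v$ is real and affine, and its linear part is positive semidefinite, hence is $O(|v(i1_3)|)$. Since $v(i1_3)=(\det Y)^{-1/2}\,\tr\,TZ$, we get
\[ \|\rho(Y^{1/2})h_t(Z)\|\ll|\tr\,TZ|^{-r-2\tau}(\det Y)^{r/2+\tau}, \]
locally uniformly in $t$. After integration over $\tr\,TX$, the integrand of $\eta(t)$ is therefore
\[ \ll(\tr\,Y)^{1-r-2\tau+(|k|-3k_3)/2}\,(\det Y)^{(r+k_3)/2+\tau-4}\,e^{-2\pi\,\tr\,TY}. \]
The exponent of $\det Y$ is at least $\tau+1$, and the total degree in $Y$ is at least $\tau-1$. So $\eta(t)$ converges and is holomorphic for $\tau>-1$.

At $t=0$ we use \eqref{E:linear} and $\int_\R(x+iy)^{-n}e(-x)\,dx=(-2\pi i)^ne^{-2\pi y}/(n-1)!$. They give
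\[ \eta(0)=\kappa\,(2\pi i)^r\Big(\int_{Y>0}\rho(Y)(\det Y)^{-4}e^{-4\pi\,\tr\,TY}\,dY\Big)R(A). \]
The operator in parentheses is positive definite. The entries of $\rho(Y)(\det Y)^{-4}$ are rational polynomials, homogeneous of degree $|k|-12$. Differentiating the identity
\[ \int_{Y>0}e^{-\tr\,T'Y}\,dY=\tfrac12\pi^2(\det T')^{-2} \]
at $T'=4\pi T$, we see that this operator lies in $\pi^{8-|k|}\GL(V_\Q)$.

\vskip 5pt
By Proposition \ref{P:diff}, we can choose $f'$ and $R$ with $(\sa(T,\delta(u);f'),\eta(0))\neq0$. The left side of \eqref{E:unfold} is regular at $t=0$ by Theorem \ref{T:eis}. So analytic continuation shows that $L^S(s,f,\spin)$ is holomorphic at $m$. Setting $t=0$, for any $f'$ and $R$, gives the formula.
\end{proof}

\subsection{\bf Conclusion}

\begin{proof}[Proof of Theorem \ref{T:main}]
By Proposition \ref{P:diff}, there are finitely many triples $(T_i,u_i,R_i)$, with a common large $S$, such that the linear forms
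\[ \lambda_i(f')=\big(\sa(T_i,\delta(u_i);f'),\ \Theta_iR_i(A_i)\big) \]
span the dual of $\cV$. Let $F_i\in\cV$ be the image of $F_{\alpha(T_i,u_i,\omega),R_i}$ under ${\rm pr}_\cV$. Apply Proposition \ref{P:integral} to $(\cV,T_i,u_i)$ and to $(\sigma\cV,T_i,u_\sigma u_i)$. By Lemma \ref{L:proj}, Theorem \ref{T:eis}, \eqref{E:galois} and \eqref{E:sigmaalpha}, we have for all $f'\in\cV$
\[ \langle f',F_i\rangle=\cL(f)\,\lambda_i(f'),\qquad\langle\sigma f',\sigma F_i\rangle=\cL(\sigma f)\,\sigma(\lambda_i(f')). \]

If $\cL(f)=0$, then all $F_i$ vanish, and so $\cL(\sigma f)=0$. Otherwise the $F_i$ span $\cV$. Like $f$, they are fixed by $\Aut(\C/\Q^{\rm cm})$, so $f=\sum x_iF_i$ with $x_i\in\Q^{\rm cm}$. Then $\langle f,f\rangle=\cL(f)\sum\bar x_i\lambda_i(f)$. As $\sigma$ commutes with complex conjugation on $\Q^{\rm cm}$, we obtain in both cases
\[ \sigma\big(\cL(f)/\langle f,f\rangle\big)=\cL(\sigma f)/\langle\sigma f,\sigma f\rangle. \]
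By \eqref{E:dirichlet}, the product $L^S(2m,\omega)L^S(2m+2,\omega)$ is a nonzero equivariant multiple of $\pi^{4m+2}\mathfrak g(\omega)^2$. This proves the equivariance of $\mathcal A(m,f)$. Its algebraicity follows, as $f$ is fixed by $\Aut(\C/\overline\Q)$.

Finally, $m\equiv|k|/2\bmod\Z$, so the inverse of an unramified Euler factor at $m$ is the eigenvalue of a rational Hecke operator, and is equivariant. If it is nonzero, we may remove its prime from $S$. It is nonzero if $f$ is tempered, and if $m>1$ by Lemma \ref{L:satake}(i). The case $N=1$ is checked at the start of the next section.
\end{proof}

\section{\bf An Application: Forms of Level One}\label{S:level1}

\subsection{\bf The triality lift}
Let $f$ be an eigenform of level one with $k_3\geq4$, balanced or not. Then $\omega=1$ and the $w_i$ are integers. We use the following results of Chenevier and Gan \cite[\S 7]{CG}.
\begin{itemize}
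\item We have $\Lambda(s,f)=\Lambda(1-s,f)$.
\item There is an automorphic representation $\Pi$ of $\GL_8$, with infinitesimal character $(\pm w_i)$ and Satake parameters $\spin({\rm c}_p(f))$ at all $p$. It is an isobaric sum of unitary cuspidal representations, possibly twisted by $|\cdot|^{\pm1/2}$.
\item If $f$ is of general type and $w_4\neq0$, then $\Pi$ is cuspidal and orthogonal.
\end{itemize}
By the second statement and the Jacquet--Shalika bound, no Euler factor of $L(s,f,\spin)$ has a pole at $s=1$. This completes the proof of Theorem \ref{T:main}.

\begin{prop}\label{P:sharp}
Assume that $f$ is of general type and $w_4\neq0$. There is a cuspidal eigenform $f^\sharp$ for $\Sp_8(\Z)$, of weight $(w_1+1,w_2+2,w_3+3,w_4+4)$ and with algebraic Fourier coefficients, whose standard parameter is $\Pi\boxplus1$. Let $1\leq m\leq w_4$, and let $\chi$ have parity $(-1)^m$, with $\chi^2\neq1$ if $m=1$. Then
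\[ L(m,f\otimes\chi,\spin)\in\pi^{4m+w_1+w_2+w_3+w_4}\,\langle f^\sharp,f^\sharp\rangle\,\overline\Q. \]
\end{prop}

Here the Petersson norm in genus $4$ is taken for the measure $(\det Y)^{-5}dX\,dY$.

\begin{proof}
By Arthur's multiplicity formula (\cite{A}, \cite{AMR}, \cite[\S 8.5]{CL}), the form $f^\sharp$ exists provided that the product of the four alternating signs attached to $w_1,\dots,w_4$ equals $\epsilon(1/2,\Pi)$. Both are $+1$, the latter because $\Pi$ is orthogonal.

Now recall the algebraicity of standard $L$-values (\cite{L1,L2}; see also \cite{HPSS}, and \cite[Thm. 1.1]{HK} for the statement at $1-m$). Let $F$ be a cuspidal eigenform of genus $n$ and weight $\lambda$, with algebraic Fourier coefficients. Let $1\leq m\leq\lambda_n-n$, and let $\chi$ have parity $(-1)^{m+n}$, with $\chi^2\neq1$ if $m=1$. Then
\[ L^S(m,F,\std\otimes\chi)\in\pi^{|\lambda|-n(n+1)/2+(n+1)m}\,\langle F,F\rangle\,\overline\Q. \]
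Apply this to $f^\sharp$, and divide by $L(m,\chi)\in\pi^m\overline\Q^\times$.
\end{proof}

\subsection{\bf The period relation}

\begin{proof}[Proof of Corollary \ref{C:level1}]
For a balanced weight, $\sum w_i=|k|-6$. So $\prod_i\Gamma_\C(m+w_i)$ lies in $\pi^{-(4m+|k|-6)}\Q^\times$, and (i) for $m\geq1$ is Theorem \ref{T:main} with $S$ empty. The functional equation gives the other critical points.

For (ii), take $m=1$ and an odd character $\chi$ with $\chi^2\neq1$. Then $L(1,\Pi\otimes\chi)\neq0$ by Jacquet--Shalika. Compare Proposition \ref{P:sharp} with Theorem \ref{T:main} for $f\otimes\chi$.
\end{proof}

\section{\bf Appendix A: The Unramified Integral}

In this appendix, $p$ is odd and $T\in\GL_3(\Z_p)$. The unramified calculation in \cite{Po} rests on a global theorem about scalar-valued forms of level one. We deduce from it the local identity which we need.

\subsection{\bf The local identity}
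Let $\mathcal W_T$ be the space of all functions $W$ on $G(\Q_p)/G(\Z_p)$ with $W(n(X)g)=\psi(\tr\,TX)W(g)$. The Hecke algebra acts on it, and we name Hecke operators by their Satake transforms. Let $\varpi$ be translation by the scalar $p$. Giving $G(\Z_p)$ and $U_0(\Z_p)$ volume $1$, put
\[ I_n(W)=\int_{U_0(\Q_p)\backslash G(\Q_p),\ \ord\,\nu(g)=n}\alpha_p^\circ(\ell g)\,|\nu(g)|^2\,W(g)\,dg. \]

\begin{prop}\label{P:unram}
For all $W\in\mathcal W_T$, we have an identity of formal series
\[ \sum_nI_n(W)\,x^n=\Big(\frac{(1-\varpi x^2)(1-p^{-2}\varpi x^2)}{\det(1-x\,\spin)}\,W\Big)(1). \]
\end{prop}

In particular, if $W$ has the Hecke eigenvalues of $f$ and $x=p^{-s}$, the sum is $W(1)$ times the Euler factor at $p$ of $L(s,f,\spin)/L(2s,\omega)L(2s+2,\omega)$. We need two published results.
\begin{itemize}
\item[(E)] (Evdokimov \cite{Ev}, in the form given in \cite[\S 4]{Po}.) Let $\phi=\sum\sa(T')e(\tr\,T'Z)$ be a cuspidal eigenform for $\Sp_6(\Z)$ of even scalar weight $l$. Let $T$ be half-integral and correspond to a maximal order of $B$. Then
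\[ \sum_{\lambda,D}\frac{\sa(\lambda\det(D)\,D^{-1}T\,{}^tD^{-1})}{\lambda^{s+3l/2-3}\,(\det D)^{s+l/2}}=\sa(T)\,\frac{L(s,\phi,\spin)}{\zeta(2s)\,\zeta^B(2s+2)}. \]
The sum is over integers $\lambda\geq1$, and over integral matrices $D$ of positive determinant, modulo ${\rm SL}_3(\Z)$, such that $\det(D)D^{-1}T\,{}^tD^{-1}$ is half-integral. In $\zeta^B$ the primes ramified in $B$ are omitted.
\item[(K)] Given finitely many positive half-integral $T'$, inequivalent under $\GL_3(\Z)$, the linear forms $\sa(T')$ are independent on the cusp forms for $\Sp_6(\Z)$ of large even weight. This follows from the asymptotic orthogonality of Poincar\'e series \cite{KST}.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{P:unram}]
Write $\nu=\lambda\det D$. The modulus character of $P$ on $\sm(\nu,D)$ is $|\lambda|^6|\det D|^2$. By \eqref{E:action}, the linear part of $\ell\,n(X)\sm(\nu,D)$ is integral if and only if $D$ and $\det(D)D^{-1}T\,{}^tD^{-1}$ are. The integral over $U_0\backslash U$ then gives $|\lambda|$ if $\lambda\in\Z_p$, and $0$ otherwise. Thus
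\begin{equation}\label{E:In}
I_n(W)=\sum_D|\lambda|^{-3}\,W(\sm(p^n,D)),
\end{equation}
summed over the $D\in\GL_3(\Q_p)/\GL_3(\Z_p)$ satisfying these three integrality conditions.

Fix $n$. The coefficient of $x^n$ on the right of the proposition is a Hecke operator supported on integral matrices with $\ord\,\nu=n$. So the difference of the two coefficients of $x^n$ has the form
\[ \sum_Dc(D)\,W(\sm(p^n,D)), \]
over cosets for which $D$, $p^nD^{-1}$ and $T_D=p^nD^{-1}T\,{}^tD^{-1}$ are integral. We must show that all $c(D)$ vanish. All unimodular ternary forms over $\Z_p$ are similar, and translation by $M(\Z_p)$ respects both sides. So we are free to choose $T$.

Let $T$ be the matrix of the form
\[ t_1x_1^2+x_1x_2+t_2x_2^2+x_2x_3+t_3x_3^2, \]
with integers $t_1>p^n$, then $t_2$ large, then $t_3$ large. By Dirichlet's theorem we may arrange that $4\det T=(4t_1t_2-1)t_3-t_1$ is a prime other than $p$. This is the reduced discriminant of the associated order \cite[\S 3]{Po}, which is therefore maximal.

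We claim that an isometry of this form with entries in $p^{-n}\Z$ is $\pm1$. Let $\epsilon_1,\epsilon_2,\epsilon_3$ be the standard basis. As $t_2$ and $t_3$ are large, the isometry preserves $\Q\epsilon_1$ and $\Q\epsilon_1+\Q\epsilon_2$, and up to sign it fixes $\epsilon_1$. It then sends $\epsilon_2$ to itself or to $-\epsilon_2+\epsilon_1/t_1$, and the latter has too large a denominator. It finally sends $\epsilon_3$ to itself or to $-\epsilon_3+(4t_1\epsilon_2-2\epsilon_1)/(4t_1t_2-1)$, which is excluded in the same way. This proves the claim.

Choose the representatives $D$ in $M_3(\Z)$, with determinant a power of $p$. By the claim, the $T_D$ are pairwise inequivalent under $\GL_3(\Z)$. The $T$-th adelic Fourier coefficient of a form $\phi$ as in (E) defines an element of $\mathcal W_T$ with
\[ W(\sm(p^n,D))=(\lambda^3\det D)^{-l/2}\,\sa(T_D). \]
By \eqref{E:In}, the coefficient of $p^{-ns}$ in (E) reads $\sum_Dc(D)(\lambda^3\det D)^{-l/2}\sa(T_D)=0$. This holds for all eigenforms, hence for all cusp forms of weight $l$. By (K), all $c(D)$ vanish.
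\end{proof}

\subsection{\bf A vanishing statement}

\begin{cor}\label{C:kill}
The identity \eqref{E:kill} holds.
\end{cor}

\begin{proof}
We work on $\bar G={\rm PGSp}_6(\Q_p)$, whose spherical Hecke operators are invariant under $g\mapsto g^{-1}$. Put $Q_z=\det(1-p^{2-z}\,\spin)$ and $\phi_z=Q_z\Phi_z(\ell,\,\cdot\,)$. For ${\rm Re}(z)$ large,
\[ \Phi_z(\ell,g)=(1-p^{-2z})\sum_{i\in\Z}\alpha_p^\circ(\ell p^ig)\,|\nu(p^ig)|^z. \]
Let $W\in\mathcal W_T$ be a function on $\bar G$ with compact support modulo $U$. Applying Proposition \ref{P:unram} to $Q_zW$, with $x=p^{2-z}$, we get
\[ \int_{U_0\backslash\bar G}\phi_z(g)W(g)\,dg=c(z)\,W(1),\qquad c(z)=(1-p^{-2z})(1-p^{2-2z})(1-p^{4-2z}). \]
As $W$ is arbitrary,
\[ \int_{U_0\backslash U}\phi_z(n(X)g)\,\psi(\tr\,TX)\,dX=c(z)\,\Psi_0(g), \]
where $\Psi_0$ is independent of $z$ and supported on the image of $U(\Q_p)G(\Z_p)$. Since $\phi_z(\delta(y)g)=|y|^z\phi_z(g)$, this determines the Fourier transform of $\phi_z$ along $U_0\backslash U$ at every nonzero frequency. Fourier inversion gives
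\[ \phi_z(g)=c(z)\int_{\Q_p^\times}|y|^{-1-z}\,\Psi_0(\delta(y)g)\,dy. \]
The integrand is supported on at most one value of $|y|$. So both sides are Laurent polynomials in $p^z$, and the equality holds for all $z$. As $c(2)=0$, we have $\phi_2=0$. This is \eqref{E:kill} for $v\in\Omega(\Q_p)$. The general case follows by continuity, since $\Omega(\Q_p)$ is dense in $\cC(\Q_p)$.
\end{proof}

\end{document}
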